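\documentclass[11pt,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{ThmA}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}
\newcommand{\bA}{\mathbf A}
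\newcommand{\bH}{\mathbf H}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\g}{\mathfrak g}
\newcommand{\hatt}{\hat{\mathfrak t}}
\newcommand{\lt}{(\!(t)\!)}
\title[Fractional Hecke Eigensheaves on Hitchin Fibres]{Fractional Hecke Eigensheaves on Hitchin Fibres:\\ the case of a semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the mirrors of the orbifold points of the moduli of Higgs bundles for any semisimple group. They satisfy the fractional Hecke eigenproperty of Frenkel and Witten for every classical limit Hecke functor, at every point of the curve, and over the whole Hitchin base. We find their supports when the Higgs field is generically regular semisimple, and prove a character formula for their limit cycles in general. We also show that the conjecture of Frenkel and Witten on maximal automorphism groups holds exactly when all simple factors of the dual group have type $A$ or $C$.
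\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Dual Hitchin Fibrations}\hfill

Fix a connected semisimple complex group $G$ with Langlands dual $\hat G$, and a connected smooth projective complex curve $C$ of genus $g>1$. The stacks $\M=T^*\Bun_G$ and $\hat\M$ of Higgs bundles for the two groups are fibred over one Hitchin base $A$. Donagi and Pantev \cite{DP} proved that the general fibres are dual, and conjectured a derived equivalence which turns tensor products into Hecke functors. It should send a point $x\in\hat\M_a$ to a sheaf $\bA_x$ on $\M_a$, the \emph{mirror} of $x$.

For integral spectral curves in type $A$, the equivalence is Arinkin's Fourier--Mukai transform \cite{Ari,FHR}. Toda \cite{To1,To2} proved its compatibility with the Hecke functor of the standard representation of $\GL_n$, and extended it to certain reducible spectral curves. For other groups, Li \cite{Li} constructed a fully faithful functor from the regular locus.

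\subsection*{Orbifold Points and Reducible Fibres}\hfill

A stable Higgs bundle $x$ has a finite automorphism group $\Gamma$. Frenkel and Witten \cite[\S1.5]{FW} predict that its mirror splits into pieces $\bA_x(\xi)$, indexed by the irreducible representations $\xi$ of $\Gamma$, and that this splitting reflects the reducibility of $\M_a$.

Let $A^\heartsuit\subset A$ be the generically regular semisimple locus. It contains the elliptic locus $A^{ell}$. For $a\in A^\heartsuit$, the irreducible components $\M_a^\chi$ of $\M_a$ are indexed by the characters $\chi$ of a diagonalisable group $K_a$. Frenkel and Witten conjecture that $\Aut(x)\subset K_a$ for all $x\in\hat\M_a$, with equality for some $x$. Ruan and Shu proved this for $G=\SL_n$, and found the supports of the $\bA_x(\xi)$ over $A^{ell}$ \cite[Theorems 3.4.5 and 7.1.2]{RS}.

\subsection*{Fractional Hecke Eigenproperty}\hfill

A representation $V$ of $\hat G$ gives a Higgs vector bundle $V_x$ with an action of $\Gamma$, which we view as a sheaf on $T^*C$. It also gives a classical limit Hecke functor $\bH_V$, from sheaves on $\M$ to complexes on $\M\times T^*C$ \cite[\S2]{DP}. The \emph{fractional Hecke eigenproperty} is an isomorphism
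\begin{equation}\label{eq-frac}
\bH_V\bA_x(\xi)\cong\bigoplus_{\xi'\in\Irr\Gamma}\bA_x(\xi')\boxtimes\Hom_\Gamma(\xi',\xi\otimes V_x).
\end{equation}
The main theorem of Ruan and Shu \cite[Theorem 7.2.2]{RS} is a substitute for \eqref{eq-frac}. It assumes $G=\SL_n$ and $a\in A^{ell}$, and it replaces $\bH_V$ by translations of the Hitchin fibre. They leave \eqref{eq-frac} itself as an open problem. We remove all three restrictions.

To define the mirror in general we follow the proposal of Donagi and Pantev \cite{DP0} to use non-abelian Hodge theory (see also \cite{DPS}). A stable $x$ corresponds to an irreducible local system $\sigma$ with the same automorphisms. The geometric Langlands theorem \cite{GR,GLC} attaches to $(\sigma,\xi)$ a simple $\mathcal D$-module $F_\sigma(\xi)$ on $\Bun_G$. We let $\bA_x(\xi)$ be the Higgs sheaf of this $\mathcal D$-module, twisted by half-densities, and put $\bA_x=\bigoplus_\xi\bA_x(\xi)^{\oplus\dim\xi}$. For $\SL_n$ over $A^{ell}$ we recover the sheaves of Ruan and Shu (Proposition \ref{Prop-SL}).

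\subsection*{Main Results}\hfill

We first decide the conjecture on automorphism groups. Its second half is false for most types.

\begin{ThmA}[Theorem \ref{Thm-Aut}]\label{T1}
For $a\in A^\heartsuit$, the group $K_a$ is the union of the groups $\Aut(x)$ with $x\in\hat\M_a$. If all simple factors of $\hat G$ have type $A$ or $C$, one of these groups equals $K_a$. For every other $\hat G$ there is an $a\in A^{ell}$ for which none does.
\end{ThmA}

For example, let $G=\mathrm{Sp}_6$ and take the characteristic polynomial $(y^2-q)(y^2-2q)(y^2-3q)$, where $q$ is a quadratic differential with simple zeros. Then $\M_a$ has four components, but no point of $\hat\M_a$ has more than two automorphisms.

The description of the supports, on the other hand, holds for all groups.

\begin{ThmA}[Theorem \ref{Thm-Supp}]\label{T2}
Let $x\in\hat\M_a$ be stable, with $a\in A^\heartsuit$. Then $\bA_x$ is torsion-free of rank one on $\M_a$, and
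\[\Supp\bA_x(\xi)=\bigcup_{\chi|_\Gamma=\xi}\M_a^\chi.\]
\end{ThmA}

Outside $A^\heartsuit$ the fibres can be non-reduced and $\Gamma$ can be non-abelian. There we obtain a character formula. Write $\lim Z$ for the limit of a cycle $Z$ on $\M$ as the Higgs field is scaled to zero. The cycle $\lim[\bA_x(\xi)]$ is the characteristic cycle of $F_\sigma(\xi)$. If $x$ is nilpotent, it is also the cycle of $\bA_x(\xi)$ itself.

\begin{ThmA}[Theorem \ref{Thm-Char}]\label{T3}
Let $x$ be any stable $\hat G$-Higgs bundle and let $\kappa\in\Gamma$. The pair $(x,\kappa)$ can be deformed through stable pairs to a pair $(x',\kappa')$ lying over some $a'\in A^\heartsuit$. For every such deformation,
\[\sum_{\xi\in\Irr\Gamma}\tr\xi(\kappa)\,\lim[\bA_x(\xi)]=\lim\sum_{\chi\in K_{a'}^\vee}\chi(\kappa')\,[\M_{a'}^\chi].\]
\end{ThmA}

By orthogonality of characters, this gives the characteristic cycle of every simple summand of every Hecke eigensheaf with irreducible eigenvalue. For $\kappa=1$ and adjoint $G$, that is, for the eigensheaf as a whole, the formula is due to Gaitsgory and Raskin \cite[\S6]{GR}.

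Our main result is the following. In it, $T_\lambda$ is the translation of $\M_a$ by a cocharacter $\lambda$ at any point of $C$ where $a$ is regular semisimple.

\begin{ThmA}[Theorem \ref{Thm-Main}]\label{T4}
Let $a\in A$ be arbitrary and let $x\in\hat\M_a$ be stable. Each $\bA_x(\xi)$ is a nonzero Cohen--Macaulay sheaf supported on a union of components of $\M_a$. Moreover:
\begin{itemize}
\item[(i)] $\bH_V\bA_x\cong\bA_x\boxtimes V_x$ for every representation $V$ of $\hat G$.
\item[(ii)] The fractional Hecke eigenproperty \eqref{eq-frac} holds for all $V$ and $\xi$.
\item[(iii)] If $a\in A^\heartsuit$, then $T_{\lambda*}\bA_x(\xi)\cong\bA_x(\xi\otimes\lambda|_\Gamma)$ for all $\lambda$.
\item[(iv)] If $a\in A^{ell}$, then $\End\bA_x(\xi)=\C$.
\end{itemize}
\end{ThmA}

These results have three limits. Higgs fields take values in $\Omega_C$, the case in which Donagi and Pantev define their functors, whereas \cite{RS} also allows twists of larger degree. For $a\notin A^\heartsuit\cup\{0\}$ we determine only the limit of the cycle of $\bA_x(\xi)$. Outside type $A$ we make no claim about a Fourier--Mukai kernel.

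\subsection*{Organisation and strategy}\hfill

Section \ref{S2} states what we use from twistor $\mathcal D$-modules and from the geometric Langlands theorem, and defines $\bH_V$. Section \ref{S3} proves Theorem \ref{T1}, without using Section \ref{S2}. In Section \ref{S4} we isolate one piece of $\bH_V$ by means of the cotangent direction of $C$: an eigenvalue attained only by an extremal weight cuts out a single translation.

In Section \ref{S5} we transfer the eigenproperty from $\mathcal D$-modules to Higgs sheaves. The extremal pieces then confine the mirror to one Hitchin fibre. They also spread the Whittaker normalisation from one component to all the others, which gives Theorem \ref{T2}. Theorem \ref{T3} follows by deforming one automorphism at a time. Section \ref{S6} completes the proof of Theorem \ref{T4}.

\subsection*{Notations}\hfill

Let $T\subset G$ and $\hat T\subset\hat G$ be dual maximal tori, with Weyl group $W$, and let $\X=X_*(T)=X^*(\hat T)$. The equality $\mathfrak t^*=\hatt$ identifies the two Hitchin bases. We identify $\g^*$ with $\g$ by the Killing form. The Hitchin map of $G$ is $h$. We fix a square root of $\Omega_C$. It gives a Hitchin section $\epsilon:A\to\M$, and the Pfaffian square root $\mathcal L$ of the canonical bundle of $\Bun_G$ \cite[\S4]{BD}. The character group of a diagonalisable group $K$ is $K^\vee$, written additively. A local coordinate at $p\in C$ is denoted by $t$.

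\section{Preliminaries}\label{S2}

\subsection{Higgs sheaves}\hfill

A Higgs sheaf on a smooth variety $Y$ is a quasi-coherent sheaf on $T^*Y$, that is, an $\mathcal O_Y$-module with a Higgs field. Inverse images and tensor products are the derived ones for $\mathcal O$-modules, with the induced Higgs fields. The direct image $f_+$ along $f:Y\to Y'$ is the derived pullback to $Y\times_{Y'}T^*Y'$, twisted by $\omega_{Y/Y'}$ and pushed forward to $T^*Y'$. For smooth $f$, it is computed by the Koszul complex $\F\otimes\Omega_f^\bullet$ ending in degree $0$. We use the same symbols for the corresponding operations on left $\mathcal D$-modules.

\begin{Thm}[Sabbah, Mochizuki]\label{Thm-Dol}
For $Y$ smooth and quasi-projective, there is a linear functor $\Dol$ from semisimple regular holonomic $\mathcal D_Y$-modules to coherent sheaves on $T^*Y$, with the following properties.
\begin{itemize}
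\item[(i)] On local systems on $C$ it is the non-abelian Hodge correspondence. On polarisable Hodge modules it takes the associated graded of the Hodge filtration.
\item[(ii)] External products and non-characteristic inverse images preserve semisimplicity and commute with $\Dol$.
\item[(iii)] If $f$ is projective on $\Supp F$, then $\mathcal H^if_+F$ is semisimple and $\Dol\mathcal H^if_+F\cong\mathcal H^if_+\Dol F$.
\item[(iv)] $\Dol F$ is Cohen--Macaulay of pure dimension $\dim Y$, and $\lim[\Dol F]=\CC(F)$.
\end{itemize}
The isomorphisms in (ii) and (iii) are natural, and respect composition, base change and the projection formula.
\end{Thm}

We explain how to read this off from the literature; see also \cite[Appendix]{Kr}. By \cite{Mo1} and \cite[Theorem 1.4.4]{Mo2}, the minimal extension of $F$ to a compactification lifts functorially to a pure imaginary polarisable twistor $\mathcal D$-module. Its underlying $\mathcal R$-module $\mathcal R(F)$ is flat over a line with coordinate $z$, and has fibre $F$ at $z=1$. The fibre at $z=0$, restricted to $Y$, is $\Dol F$. The algebraic theory is in \cite[Chapter 14]{Mo3}, and the comparison with Hodge modules is in \cite[\S13.5]{Mo3}.

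Part (iii) is the direct image theorem \cite[Theorem 6.1.1]{Sab}, which includes flatness in $z$. For (ii), see \cite[\S3.7]{Sab} and \cite[Chapter 14]{Mo3}. The essential case is a non-characteristic smooth hypersurface. The vanishing cycles of $F$ are then zero, hence so are those of its twistor lift, and the restriction is the module of nearby cycles. The compatibilities hold because all the operations are carried out on twistor modules before specialising $z$.

The dual of $\mathcal R(F)$ lies in one degree and is flat in $z$ \cite[Theorem 13.3.1]{Mo3}, so $\Dol F$ is Cohen--Macaulay. Finally, $\mathcal R(F)$ is holonomic and flat in $z$, so the characteristic cycle of its fibre is independent of $z$. At $z=0$ this cycle is $\lim[\Dol F]$.

By (ii) and smooth descent, $\Dol$ takes a semisimple regular holonomic $\mathcal D$-module on $\Bun_G$ to a coherent sheaf on $\M$.

\subsection{Hecke functors}\label{SS-Hecke}\hfill

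The Hecke stack classifies tuples $(p,E,E',\beta)$, where $\beta:E\to E'$ is an isomorphism of $G$-bundles over $C\setminus p$. Let $\pi$ and $\pi'$ send such a tuple to $E$ and to $(E',p)$. The stratum $\Hk_\mu$ of relative position $\mu$ is smooth over $\Bun_G\times C$, both through $(E,p)$ and through $(E',p)$. Geometric Satake attaches to $V$ a direct sum $\IC_V$ of intersection cohomology Hodge modules of closures of strata.

To form $\gr\IC_V$ we need a smooth ambient space. Let $U\to\Bun_G$ be a smooth quasi-projective chart for $E'$, and let $N$ be a faithful representation of $G$. Let $Y$ classify a point of $U\times C$, a $G$-bundle $E$, and an injection $b:N_E\to N_{E'}(kp)$, subject to $H^1(C,N_E^*\otimes N_{E'}(kp))=0$. Then $Y$ is smooth over $\Bun_G\times U\times C$. It is quasi-projective, being open in a scheme that is affine and of finite type over a Quot scheme. For large $k$ it contains the support of $\IC_V$ over $U$ as a closed subvariety, which is projective over $U\times C$. On this chart, put
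\[
H_VF=\pi'_+(\pi^*F\otimes\IC_V),\qquad
\bH_V\F=\mathcal L\otimes\pi'_+\big(\pi^*(\mathcal L^{-1}\otimes\F)\otimes\gr\IC_V\big).
\]
The first is the usual Hecke functor on $\mathcal D$-modules. The second is the functor of \cite[\S2]{DP}, normalised by half-densities. Neither depends on $Y$, by the projection formula. We only use the cohomology sheaves of $\bH_V\F$, which descend to $\M\times T^*C$. An isomorphism of $\bH_V\F$ with a sheaf includes the vanishing of cohomology in nonzero degrees.

Write $\bH_{V,p}$ for the derived restriction to $p$. The coordinate on $T^*_pC$ acts on it as an endomorphism. Composing the maps $b$ extends the convolution morphism to the ambient spaces. So Theorem \ref{Thm-Dol}, applied to $\IC_V*\IC_{V'}\cong\IC_{V\otimes V'}$, together with base change and the projection formula, gives
\begin{equation}\label{eq-conv}
\bH_{V,p}\bH_{V',p}\F\cong\bH_{V\otimes V',p}\F.
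\end{equation}
We use this only when $\bH_{V',p}\F$ is a sheaf.

\begin{Lem}\label{Lem-transfer}
For a semisimple regular holonomic $F$ on $\Bun_G$, there are isomorphisms
\[\mathcal H^i\bH_V(\mathcal L\otimes\Dol F)\cong\mathcal L\otimes\Dol(\mathcal H^iH_VF),\]
natural in $F$ and $V$ and compatible with \eqref{eq-conv}.
\end{Lem}
\begin{proof}
The stratification by the $\Hk_\mu$ is locally an orbit stratification. Hence the characteristic variety of $\IC_V$ lies in the union of the conormal bundles of the strata. Each stratum is smooth over $\Bun_G\times C$ through $(E,p)$. So the tensor product $\pi^*F\otimes\IC_V$ is non-characteristic, and so is its restriction to a point of $C$. Now apply Theorem \ref{Thm-Dol} (i)--(iii).
\end{proof}

\subsection{Hecke eigensheaves}\hfill

Let $\mathbb L$ be the geometric Langlands equivalence \cite{GR,GLC} from $\mathcal D$-modules on $\Bun_G$ to $\mathrm{IndCoh}_{\mathrm{Nilp}}(\LS_{\hat G})$. We remove the half twist by means of $\mathcal L$. We label local systems so that $H_V$ corresponds to tensoring with the universal local system in the representation $V$.

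The irreducible local systems form a smooth open Deligne--Mumford substack $\LS^{irr}$. For $\sigma\in\LS^{irr}$ with automorphism group $\Gamma$, let $\iota:B\Gamma\to\LS_{\hat G}$ be the inclusion. For a representation $\xi$ of $\Gamma$, put $F_\sigma(\xi)=\mathbb L^{-1}(\iota_*\xi)$. Write $F_\sigma$ when $\xi$ is the regular representation.

\begin{Thm}[\cite{GR,GLC,FR}]\label{Thm-GLC}
After a cohomological shift independent of $\sigma$, the following hold.
\begin{itemize}
\item[(i)] For irreducible $\xi$, the module $F_\sigma(\xi)$ is simple and regular holonomic, with nilpotent singular support.
\item[(ii)] $F_\sigma$ is a Hecke eigensheaf with eigenvalue $\sigma$, and any other is its tensor product with a complex of vector spaces. Moreover,
\[H_VF_\sigma(\xi)\cong\bigoplus_{\xi'\in\Irr\Gamma}F_\sigma(\xi')\boxtimes\Hom_\Gamma(\xi',\xi\otimes V_\sigma).\]
\item[(iii)] The component of the nilpotent cone through $\epsilon(0)$ has multiplicity $\dim\xi^\Gamma$ in $\CC(F_\sigma(\xi))$.
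\end{itemize}
\end{Thm}

For (i), see \cite{FR} and \cite[\S6]{GR}. Part (ii) follows from the linearity of $\mathbb L$ over $\mathrm{QCoh}(\LS_{\hat G})$ and the projection formula for $\iota$. For (iii), the functor $\mathbb L$ identifies the Whittaker coefficient with global sections, which here are $\xi^\Gamma$. By \cite[Theorem 6.1.2.1]{FR}, the Euler characteristic of the Whittaker coefficient is the stated multiplicity, up to sign.

\section{Hitchin Fibrations}\label{S3}

\subsection{Components of Hitchin fibres}\label{SS-Comp}\hfill

Let $a\in A^\heartsuit$, and let $C^\circ\subset C$ be the open set where $a$ is regular semisimple. Choose $p\in C^\circ$ and $s\in\hatt$ above $a(p)$. The cameral cover of $C^\circ$ has a monodromy group $W_a\subset W$. The local monodromies around $C\setminus C^\circ$ generate a normal subgroup $I_a$ of it. The point $a$ is \emph{elliptic} if $\hatt^{W_a}=0$. In that case $\M_a$ is proper and all points of $\hat\M_a$ are stable.

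For a subgroup or an element $H$ of $\hat T$, let $W_H$ be its pointwise stabiliser in $W$. Let $W_H^0$ be generated by the reflections in the roots of $\hat G$ that are trivial on $H$. The centraliser $\hat G_H$ has component group $W_H/W_H^0$, and its identity component has Weyl group $W_H^0$.

The choice of $s$ reduces each Higgs bundle in the formal neighbourhood of $\M_a$ to $T$ on the formal disc at $p$. Regluing by $t^{-\lambda}$ defines an action $\lambda\mapsto T_\lambda$ of $\X$ on this neighbourhood.

We use the following results of Ng\^o \cite[\S\S4.3, 4.10, 4.16, 5.5]{Ngo}. They concern regular centralisers and affine Springer fibres, and their proofs do not need his lower bound on the degree of the twist. The everywhere regular Higgs bundles form an open substack of $\M$ that is smooth over $A$. Its fibre over $a$ is dense in the reduced stack $\M_a$, and is a torsor under a Picard stack $\mathcal P_a$. The translations $T_\lambda$ give a surjection $\X\to\pi_0(\mathcal P_a)$. It identifies $\pi_0(\mathcal P_a)$ with $K_a^\vee$, where
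\begin{equation}\label{eq-Ka}
K_a=\{\kappa\in\hat T\mid W_a\subset W_\kappa,\ I_a\subset W_\kappa^0\}.
\end{equation}
We label the components $\M_a^\chi$ so that $\epsilon(a)\in\M_a^0$ and $T_\lambda\M_a^\chi=\M_a^{\chi+\lambda}$.

\subsection{Automorphism groups in the dual fibre}\hfill

Over $C^\circ$, any $x\in\hat\M_a$ reduces to the normaliser of $\hat T$, and the associated $W$-torsor is the cameral cover. An automorphism of $x$ has constant image in $\hat T/W$, because $C$ is projective. Evaluation at $p$ therefore embeds $\Aut(x)$ in $\hat T^{W_a}$.

\begin{Prop}\label{Prop-H}
A closed subgroup $H\subset\hat T$ lies in $\Aut(x)$ for some $x\in\hat\M_a$ if and only if $W_a\subset W_H$ and $I_a\subset W_H^0$.
\end{Prop}
\begin{proof}
Suppose $H\subset\Aut(x)$. We have just seen that $W_a\subset W_H$. Homomorphisms from a diagonalisable group are rigid, so $x$ reduces to $\hat G_H$ over all of $C$. The associated $\pi_0(\hat G_H)$-torsor has monodromy $\pi_1(C^\circ)\to W_a\to W_H/W_H^0$. It is unramified on $C$, so $I_a\subset W_H^0$.

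Conversely, take any point of $\hat\M_a$. Since $W_a\subset W_H$, it reduces to $\hat G_H$ over $C^\circ$. Since $I_a\subset W_H^0$, it reduces further to $\hat G_H^0$ on the punctured formal disc at each missing point. There the bundle is trivial, and the Higgs field is a regular semisimple element $\gamma\in\hat\g_H\lt$. Its image in $\hatt/W_H^0$ is integral, because $\hatt/W_H^0\to\hatt/W$ is finite. Tori over $\C\lt$ have trivial $H^1$, so $\gamma$ is conjugate under $\hat G_H^0\lt$ to the corresponding point of the Kostant section, which lies in $\hat\g_H[[t]]$. Gluing these extensions gives a $\hat G_H$-Higgs bundle on $C$ above $a$.
\end{proof}

\begin{Thm}\label{Thm-Aut}
\hfill
\begin{itemize}
\item[(i)] For $a\in A^\heartsuit$ we have $K_a=\bigcup_{x\in\hat\M_a}\Aut(x)$.
\item[(ii)] If all simple factors of $\hat G$ have type $A$ or $C$, then for each $a\in A^\heartsuit$ some $x\in\hat\M_a$ has $\Aut(x)=K_a$.
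\item[(iii)] Otherwise there is $a\in A^{ell}$ such that $\Aut(x)\neq K_a$ for all $x\in\hat\M_a$.
\end{itemize}
\end{Thm}
\begin{proof}
Part (i) follows from \eqref{eq-Ka} and Proposition \ref{Prop-H}, applied to the closed subgroup generated by one element. For the rest we use Steinberg's theorem that $W_\kappa^0$ is the stabiliser of a lift of $\kappa$ to the simply connected cover of $\hat G$. The dichotomy between types is the one familiar from his work on torsion primes \cite{St}.

(ii). Let $w\in I_a$ and let $P$ be the weight lattice of $\hat G$. Since $w$ fixes the lifts of all elements of $K_a$, every root in $(1-w)P$ is trivial on $K_a$. On each simple factor, write $w$ as a product of disjoint cycles on the standard weights $e_i$, with signs in type $C$. A positive cycle is a product of reflections in roots $e_i-we_i$. For a negative cycle of length $k$, the lattice $(1-w)\mathbb Z^k$ consists of the vectors with even coordinate sum, so it contains all roots of $C_k$. Hence $w\in W^0_{K_a}$, and Proposition \ref{Prop-H} applies with $H=K_a$.

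(iii). Choose a simple factor of another type. Its root system contains $B_3$, $D_4$ or $G_2$. Each of these contains a subsystem $A_2$ of long roots and has $-1$ in its Weyl group. Let $\Pi\subset\hatt$ be the plane of this $A_2$, and let $H$ be generated by the elements $\alpha^\vee(-1)$ with $\alpha\in A_2$.

A root other than $\pm\alpha$ pairs with $\alpha^\vee$ to $0$ or $\pm1$, and a root of $A_2$ pairs to $\pm1$ with some coroot of $A_2$. So the roots trivial on $H$ are exactly those vanishing on $\Pi$, and $W_H^0$ is the pointwise stabiliser of $\Pi$. It has index two in
\[W'=\{w\in W\mid w|_\Pi=\pm1\}.\]
The group $W'$ fixes the elements $\alpha^\vee(-1)$ in the simply connected cover. Hence $W'\subset W_\kappa^0$ for every $\kappa\in H$.

The nontrivial element of $W'/W_H^0$ acts by $-1$ on $\hatt^{W_H^0}$. This is clear if the Weyl group of our factor contains $-1$. In type $E_6$ the roots vanishing on $\Pi$ form $A_2\times A_2$, so the space is $\Pi$. In type $D_n$ with $n$ odd they form $D_{n-3}$, so the space is spanned by $e_1,e_2,e_3$, on which the element $-1$ of $D_4$ acts by $-1$.

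We now construct $a$. Choose homogeneous coordinates $f_j$ on $\hatt/W_H^0$, of degrees $d_j$, each even or odd under $W'/W_H^0$. We take those of degree at least two to be functions on the span of the coroots of $\hat G_H$. Let $q$ be a quadratic differential with simple zeros, and let $p_0\in C$ be a general point. Assign to $f_j$ a section in $H^0(\Omega_C^{d_j})$ if $f_j$ is even, and in $\sqrt q\cdot H^0(\Omega_C^{d_j-1})$ if $f_j$ is odd. Require it to vanish at $p_0$ when $d_j\geq2$, and otherwise choose it generally.

The $W$-invariant polynomials are even, so these sections define a point $a\in A$. Their values at a second general point are arbitrary, so $a\in A^\heartsuit$. By construction $W_a\subset W'$ for a suitable $s$, and the monodromy around a zero of $q$ lies outside $W_H^0$. The first derivatives at $p_0$ of the sections with $d_j\geq2$ are general. So on each simple factor of $\hat G_H^0$ all invariants vanish at $p_0$, and the one of top degree has a simple zero. The monodromy around $p_0$ is therefore a Coxeter element of $W_H^0$. With the preceding paragraph, this shows that $a$ is elliptic.

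Finally, $H\subset K_a$ by \eqref{eq-Ka}, while $I_a\not\subset W_H^0$. By Proposition \ref{Prop-H}, no $\Aut(x)$ contains $H$.
\end{proof}

\section{Computations with Hecke Correspondences}\label{S4}

\subsection{Conormal vectors}\hfill

We fix the sign in $\M=T^*\Bun_G$ as follows. Multiplying the gluing map at $p$ on the right by $1+\varepsilon v$, with $v\in\g\lt$, gives a tangent vector to $\Bun_G$. A Higgs field $\phi$ takes the value $-\operatorname{Res}\langle\phi,v\rangle$ on it. The next computation is known from the study of nilpotent singular support; compare \cite{NY} and \cite[\S20]{AGKRRV}.

\begin{Lem}\label{Lem-conormal}
Suppose that $E$ is obtained from $E'$ by regluing with $t^\nu$, in some trivialisation at $p$. Let $\phi$ and $\phi'=\gamma\,dt$ be Higgs fields on $E$ and $E'$. The covectors $\pi^*\phi$ and $\pi'^*(\phi',\eta\,dt)$ agree on the stratum through this point if and only if $\beta(\phi)=\phi'$ and $\eta=\langle\gamma(0),\nu\rangle$.
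\end{Lem}
\begin{proof}
Deform the gluing of $E'$ by $v\in\g\lt$, move the point to $t=\varepsilon u$, and replace $t^\nu$ by $(t-\varepsilon u)^\nu$. These deformations span the tangent space of the stratum. They deform the gluing of $E$ by $\Ad(t^{-\nu})v-u\nu/t$. Comparing the two covectors on $v$ gives the first condition. Comparing them on $u$ then gives the second.
\end{proof}

\subsection{Extremal eigenvalues}\hfill

Let $m'=(E',\phi')\in\M$ and $p\in C$ be arbitrary. Choose $s\in\mathfrak t^*$ above $h(m')(p)$, and let $L\subset G$ be its centraliser. Trivialise $E'$ at $p$ so that $\phi'=\gamma\,dt$, with $\gamma\in\mathfrak l[[t]]$ and $\gamma(0)-s$ nilpotent. This can be done order by order, because $\ad\gamma(0)$ is invertible on $\g/\mathfrak l$.

Call an extremal weight $\lambda$ of an irreducible $V$ \emph{isolated} if no other weight of $V$ takes the value $\langle s,\lambda\rangle$ on $s$. Such a weight is fixed by the Weyl group of $L$, so it is central in $L$. Regluing $m'$ by $t^\lambda$ then gives a Higgs bundle $m$ in the same Hitchin fibre.

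\begin{Prop}\label{Prop-extremal}
Let $\F$ be a coherent sheaf on $\M$ and let $V$ be irreducible.
\begin{itemize}
\item[(i)] If $(m',p,\eta\,dt)\in\Supp\bH_V\F$, then $\eta=\langle s,\nu\rangle$ for a weight $\nu$ of $V$.
\item[(ii)] If $\lambda$ is isolated, then $(m',p,\langle s,\lambda\rangle dt)\in\Supp\bH_V\F$ if and only if $m\in\Supp\F$.
\item[(iii)] If in addition $s$ is regular and $\F$ is supported on $\M_{h(m')}$, then the generalised eigenspace of $\bH_{V,p}\F$ for $\langle s,\lambda\rangle$ is $T_{\lambda*}\F$, naturally in $\F$.
\end{itemize}
\end{Prop}
\begin{proof}
Up to a line bundle, $\bH_V\F$ is the pushforward of a complex $\mathcal K$ on $Y\times_{U\times C}T^*(U\times C)$, whose support is proper over $T^*(U\times C)$. The sheaf $\gr\IC_V$ is supported on conormal bundles of strata. So every point of $\Supp\mathcal K$ satisfies the conditions of Lemma \ref{Lem-conormal}. Over $(m',p)$, such a point is given by some $y\in G\lt/G[[t]]$ with $\Ad(y^{-1})\gamma$ integral.

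We claim that $y\in L\lt/L[[t]]$ (compare \cite{KL}). By the Iwasawa decomposition, write $y=ln$, with $l\in L\lt$ and $n$ a loop in the unipotent radical of a parabolic with Levi factor $L$. Then $\Ad(l^{-1})\gamma$ is integral, and it acts invertibly on $(\g/\mathfrak l)[[t]]$. Induction along the central series of the radical shows that $n$ is integral. This proves the claim.

Hence $y\in L[[t]]t^\nu$ for a weight $\nu$ of $V$. After changing the trivialisation by an element of $L[[t]]$, we may take $y=t^\nu$. Integrality puts $\gamma(0)$ in a parabolic subalgebra on which $\langle\cdot,\nu\rangle$ is a character. This character kills the nilpotent element $\gamma(0)-s$. So $\eta=\langle s,\nu\rangle$, which proves (i).

If $\lambda$ is isolated and $\eta=\langle s,\lambda\rangle$, then $\nu=\lambda$, and $y=t^\lambda$ is the only possibility. By properness it is enough to study $\mathcal K$ near this point, which lies in the open stratum $\Hk_\lambda$. There $\IC_V$ is the direct image of the structure sheaf. So $\mathcal K$ comes from the Koszul complex $\pi^*\F\otimes\Omega^\bullet_{\pi'}$ on $\Hk_\lambda\times_{\Bun_G}\M$, where $\pi'$ is now restricted to $\Hk_\lambda$. By the residue pairing, the section of $\Omega_{\pi'}$ defining this complex has as its zero scheme the stack $Z$ of modifications for which $\beta(\phi)$ has no pole.

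At our point, the tangent spaces to the fibres of the two projections $Z\to\M\times C$ are the kernels of $\ad\gamma$ on
\[\g[[t]]\big/\big(\g[[t]]\cap\Ad(t^{\pm\lambda})\g[[t]]\big).\]
These spaces are finite-dimensional quotients of $(\g/\mathfrak l)[[t]]$, so the kernels vanish. In both cases the number of equations of $Z$ equals the relative dimension of $\Hk_\lambda$. Thus both projections are \'etale there, and the Koszul complex resolves the pullback of $\F$ to $Z$, twisted by $\omega_{\pi'}$. This proves (ii).

In case (iii), this part of $Z$ over $p$ is the graph of $T_\lambda$. The twists cancel, because $\omega_{\pi'}\cong\pi^*\mathcal L\otimes\pi'^*\mathcal L^{-1}$ on the fibre of $\Hk_\lambda$ over $p$ \cite[\S4.6]{BD}.
\end{proof}

Isolated weights are easy to find. Fix a $W$-invariant inner product on $\X_{\mathbb R}$, and use it to identify $\X_{\mathbb R}$ with its dual. Let $z\in\C$. If $\lambda\in\X$ lies in the same open facet as $\re(zs)$, then $\lambda$ is isolated in the irreducible representation $V^\lambda$ with extremal weight $\lambda$. Indeed, it is the only weight on which $\re(zs)$ attains its maximum.

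\section{Mirrors of Stable Higgs Bundles}\label{S5}

\subsection{Construction}\hfill

Let $x\in\hat\M_a$ be stable. Non-abelian Hodge theory on $C$ is a tensor equivalence \cite{Sim}. So $x$ corresponds to an irreducible local system $\sigma$, with $\Aut(\sigma)=\Aut(x)=\Gamma$ and $\Dol V_\sigma=V_x$. Define
\[\bA_x(\xi)=\mathcal L\otimes\Dol F_\sigma(\xi),\qquad\bA_x=\mathcal L\otimes\Dol F_\sigma.\]

\begin{Prop}\label{Prop-eigen}
Each $\bA_x(\xi)$ is nonzero and Cohen--Macaulay of pure dimension $\dim\Bun_G$, and $\lim[\bA_x(\xi)]=\CC(F_\sigma(\xi))$. These sheaves satisfy \eqref{eq-frac}. There are also isomorphisms $\bH_V\bA_x\cong\bA_x\boxtimes V_x$, natural in $V$ and compatible with \eqref{eq-conv}.
\end{Prop}
\begin{proof}
The first sentence follows from Theorem \ref{Thm-Dol} (iv) and Theorem \ref{Thm-GLC} (i). For the rest, apply Lemma \ref{Lem-transfer} to Theorem \ref{Thm-GLC} (ii), and use that $\Dol$ commutes with external products.
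\end{proof}

\subsection{Supports}\hfill

\begin{Prop}\label{Prop-fibre}
The support of $\bA_x$ lies in $\M_a$.
\end{Prop}
\begin{proof}
Let $m\in\Supp\bA_x$ and $p\in C$. Choose $s$ above $a(p)$ and $s'$ above $h(m)(p)$. We must show that they are conjugate under $W$. Fix $z\in\C$, and put $u=\re(zs)$ and $u'=\re(zs')$. For $v,v'\in\X_{\mathbb R}$, let $f(v,v')=\max_{w\in W}\langle v,wv'\rangle$.

The eigenvalues of $V_x$ at $p$ are the numbers $\langle s,\nu\rangle$, with $\nu$ a weight of $V$. Since $\bH_V\bA_x\cong\bA_x\boxtimes V_x$, Proposition \ref{Prop-extremal} (i) at $m$ shows that each of them is also the value of a weight of $V$ on $s'$. Taking $V=V^\lambda$ gives $f(u,\lambda)\leq f(u',\lambda)$ for all $\lambda\in\X$. By homogeneity and continuity we may put $\lambda=u$, and so $|u|^2\leq f(u,u')$.

Now let $\lambda\in\X$ lie in the facet of $u'$. Apply Proposition \ref{Prop-extremal} (ii) to the regluing of $m$ by $t^{-\lambda}$. It shows that $\langle s',\lambda\rangle$ is an eigenvalue of $V^\lambda_x$ at $p$. Hence $\langle u',\lambda\rangle\leq f(u,\lambda)$. Rational points are dense in the facet, so $|u'|^2\leq f(u,u')$.

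For the element $w$ attaining $f(u,u')$, we get
\[|u-wu'|^2=|u|^2+|u'|^2-2f(u,u')\leq0.\]
Thus for every $z$ there is $w$ with $\re(z(s-ws'))=0$. Since $\C$ is not a finite union of real lines, $s=ws'$ for some $w$.
\end{proof}

\begin{Prop}\label{Prop-transl}
If $a\in A^\heartsuit$, then $T_{\lambda*}\bA_x(\xi)\cong\bA_x(\xi\otimes\lambda|_\Gamma)$ for all $\lambda\in\X$.
\end{Prop}
\begin{proof}
Take $p$ and $s$ as in \S\ref{SS-Comp}, so that $\Gamma\subset\hat T$. Choose $z$ with $\re(zs)$ regular, and let $\lambda$ lie in its open chamber. The eigenspace of $V^\lambda_{x,p}$ for $\langle s,\lambda\rangle$ is the weight line of $\lambda$, on which $\Gamma$ acts by $\lambda|_\Gamma$. Restrict \eqref{eq-frac} to $p$ and take the generalised eigenspace for this eigenvalue. The right side gives $\bA_x(\xi\otimes\lambda|_\Gamma)$. The left side gives $T_{\lambda*}\bA_x(\xi)$, by Propositions \ref{Prop-fibre} and \ref{Prop-extremal} (iii). The elements of an open chamber generate $\X$, so the result holds for all $\lambda$.
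\end{proof}

\begin{Thm}\label{Thm-Supp}
If $a\in A^\heartsuit$, then $\bA_x$ is a torsion-free sheaf of rank one on $\M_a$, and
\[[\bA_x(\xi)]=\sum_{\chi|_\Gamma=\xi}[\M_a^\chi].\]
\end{Thm}
\begin{proof}
The fibres of $h$ have pure dimension $\dim\Bun_G$ \cite{Gin}. So $[\bA_x(\xi)]=\sum_\chi r(\xi,\chi)[\M_a^\chi]$ for some integers $r(\xi,\chi)\geq0$.

Inside the regular locus of $\M$, the connected components of the fibres that meet the Hitchin section form an open substack. It is smooth over $A$ and preserved by scaling. On it, scaling $[\bA_x(\xi)]$ by $c$ gives $r(\xi,0)[h^{-1}(c\cdot a)]$, which tends to $r(\xi,0)[h^{-1}(0)]$. By Proposition \ref{Prop-eigen} and Theorem \ref{Thm-GLC} (iii), $r(\xi,0)$ is $1$ for trivial $\xi$ and $0$ otherwise.

Proposition \ref{Prop-transl} gives $r(\xi\otimes\lambda|_\Gamma,\chi+\lambda)=r(\xi,\chi)$. Since $\X\to K_a^\vee$ is surjective, the formula follows. In particular, $\bA_x$ has length one at every generic point of $\M_a$. Being Cohen--Macaulay, it embeds in the product of its generic stalks. So it is killed by the ideal of $\M_a$ and is torsion-free.
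\end{proof}

\subsection{A character formula}\hfill

Let $\mathcal I$ be the stack of pairs $(x,\kappa)$ with $x$ stable and $\kappa\in\Aut(x)$. For such a pair, put
\[\CC(x,\kappa)=\sum_{\xi\in\Irr\Aut(x)}\tr\xi(\kappa)\,\CC(F_\sigma(\xi)).\]
The next lemma is an equivariant form of the constancy proved in \cite[\S6]{GR}.

\begin{Lem}\label{Lem-const}
The cycle $\CC(x,\kappa)$ is constant on each connected component of $\mathcal I$.
\end{Lem}
\begin{proof}
The harmonic metric depends continuously on a stable Higgs bundle and is preserved by its automorphisms. So a path in $\mathcal I$ gives a path of pairs $(\sigma,\kappa)$ in the inertia stack of $\LS^{irr}$.

Let $y$ be a $\C$-point of $\Bun_G$. The $\mathcal D$-module $y_!\C$ is compact, since it corepresents the continuous functor $y^!$. Hence $\mathbb L(y_!\C)$ restricts to a perfect complex $\mathcal G$ on the smooth stack $\LS^{irr}$. Up to a fixed shift, $y^!F_\sigma(\xi)=R\Hom_\Gamma(\iota^*\mathcal G,\xi)$. Therefore, up to a fixed sign,
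\[\sum_\xi\tr\xi(\kappa)\sum_i(-1)^i\dim H^i(y^!F_\sigma(\xi))=\sum_i(-1)^i\tr\big(\kappa,H^i(\iota^*\mathcal G)\big).\]
On the inertia stack, $\mathcal G$ splits into perfect complexes according to the eigenvalues of $\kappa$. So the right side is locally constant. By Kashiwara's index theorem, the characteristic cycle depends linearly on the Euler characteristics of the costalks, and the lemma follows.
\end{proof}

\begin{Lem}\label{Lem-deform}
Every connected component of $\mathcal I$ has a point over $A^\heartsuit$.
\end{Lem}
\begin{proof}
Let $(x,\kappa)\in\mathcal I$, and conjugate $\kappa$ into $\hat T$. Then $x$ reduces to $\hat G_\kappa$. Let $C'\to C$ be a connected component of the associated $\pi_0(\hat G_\kappa)$-torsor, with Galois group $\Theta$. Deformations of $(x,\kappa)$ are $\hat G_\kappa$-Higgs bundles with the same torsor. They form a cotangent stack $\mathcal N$, with a Hitchin map to the affine space $A_\kappa$ of $\Theta$-equivariant sections on $C'$ of $\hatt/W_\kappa^0$ twisted by $\Omega_{C'}$.

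Put $d=(g-1)\dim\hat G_\kappa$. The centre of $\hat\g_\kappa$ has no $\Theta$-invariants, because $\Aut(x)$ is finite. Riemann--Roch then gives $\dim A_\kappa=d$. Every component of $\mathcal N$ has dimension at least $2d$. The nilpotent cone of $\mathcal N$ is isotropic, because that of $\hat\M$ is \cite{Gin} and $\mathcal N\to\hat\M$ respects the Liouville forms. So it has dimension at most $d$, and by scaling the same holds for every fibre of $\mathcal N\to A_\kappa$. Hence every neighbourhood of $(x,\kappa)$ dominates $A_\kappa$.

It remains to find one point of $A_\kappa$ above $A^\heartsuit$. Lift $\Theta$ to the stabiliser in $W_\kappa$ of a system of positive roots of $\hat G_\kappa^0$. By the Chevalley--Weil formula, $H^0(\Omega_{C'})$ contains the regular representation of $\Theta$. So no root of $\hat G$ vanishes identically on a general element of $(H^0(\Omega_{C'})\otimes\hatt)^\Theta$. Such an element gives the required point.
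\end{proof}

\begin{Thm}\label{Thm-Char}
Let $(x,\kappa)\in\mathcal I$. Its connected component contains a pair $(x',\kappa')$ over some $a'\in A^\heartsuit$, and for any such pair
\[\CC(x,\kappa)=\lim\sum_{\chi\in K_{a'}^\vee}\chi(\kappa')\,[\M_{a'}^\chi].\]
\end{Thm}
\begin{proof}
The pair exists by Lemma \ref{Lem-deform}, and $\CC(x,\kappa)=\CC(x',\kappa')$ by Lemma \ref{Lem-const}. Now apply Proposition \ref{Prop-eigen} and Theorem \ref{Thm-Supp} to $x'$. The sum is finite over each chart of $\Bun_G$.
\end{proof}

\subsection{Comparison with the Fourier--Mukai transform}\hfill

Let $G=\SL_n$ and $a\in A^{ell}$. As in \cite{RS}, let $x$ be induced from an $\SL_n$-Higgs bundle $\tilde x$. The spectral sheaf $S_0$ of $\tilde x\otimes\Omega_C^{(1-n)/2}$ is a point of the compactified Prym variety. Ruan and Shu define the mirror as the restriction to $\M_a$ of Arinkin's Poincar\'e sheaf $\overline{\mathcal P}_{S_0}$. The choice between $\overline{\mathcal P}$ and its dual is a sign convention, which we fix by \eqref{eq-Toda} below.

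\begin{Prop}\label{Prop-SL}
We have $\bA_x\cong\overline{\mathcal P}_{S_0}|_{\M_a}$. Up to their labelling, the sheaves $\bA_x(\xi)$ are those of \cite[\S7.1]{RS}.
\end{Prop}
\begin{proof}
Let $\tilde\sigma$ correspond to $\tilde x$, and consider $F_{\tilde\sigma}$ on $\Bun_{\PGL_n}$. Its pullback along the \'etale map $\Bun_{\SL_n}\to\Bun_{\PGL_n}$ is an eigensheaf for $\sigma$, with multiplicity one at $\epsilon(0)$. By Theorem \ref{Thm-GLC}, this pullback is $F_\sigma$.

Let $\mathbf B$ be the pullback of $\Dol F_{\tilde\sigma}$ to $\Bun_{\GL_n}$, twisted by
\[\mathcal L_n=\det R\Gamma(E)^{\otimes n}\otimes\det R\Gamma\big(\det E\otimes\Omega_C^{(1-n)/2}\big)^{-1}.\]
Scalars act trivially on $\mathcal L_n$, and it restricts to $\mathcal L$ on $\Bun_{\SL_n}$. So $\mathbf B$ restricts to $\bA_x$. By Theorem \ref{Thm-Supp}, its part $\mathbf B_d$ in spectral degree $d$ has rank one on the compactified Jacobian.

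Let $\mathbf h$ be the pull-push along the correspondence of spectral sheaves $S\subset S'$ of colength one. On the smooth stack of modifications $E\subset E'$ of colength one, we have $\omega_{\pi'}=\det E'_p\otimes(E'/E)^{-n}$, and hence
\[\pi^*\mathcal L_n\otimes\pi'^*\mathcal L_n^{-1}\cong\omega_{\pi'}\otimes\Omega_C^{(1-n)/2}.\]
The eigenproperty for the standard representation therefore reads $\mathbf h\mathbf B_d\cong\mathbf B_{d+1}\boxtimes S_0$.

Over the integral spectral curves, $\overline{\mathcal P}$ defines equivalences $\Phi_d$ \cite{Ari}. They go from complexes of a fixed scalar weight on the stack of spectral sheaves of degree $0$ to complexes of weight $0$ on the stack of those of degree $d$. If $\mathcal U$ is the universal spectral sheaf, then \cite[Theorem 1.4]{To1} gives
\begin{equation}\label{eq-Toda}
\mathbf h\,\Phi_d(\mathcal G)\cong\Phi_{d+1}(\mathcal G\otimes\mathcal U).
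\end{equation}
Put $\mathcal G_d=\Phi_d^{-1}\mathbf B_d$. Then $\mathcal G_d\otimes\mathcal U\cong\mathcal G_{d+1}\boxtimes S_0$. Take the derived fibre at a point $S\in\Supp\mathcal G_d$. A nonzero sum of shifts of $S$ is then a sum of shifts of $S_0$, so $S\cong S_0$.

Thus $\mathcal G_d$ is supported at $S_0$. On sheaves supported there, $\Phi_d$ is exact, and it takes a sheaf of length $l$ to one of generic length $l$. Hence $\mathcal G_d$ is a skyscraper sheaf of length one, and $\mathbf B_d\cong\overline{\mathcal P}_{S_0}$.

Both decompositions of $\bA_x$ have $|\Gamma|$ nonzero terms, and those of \cite[Lemma 7.1.1]{RS} are simple. They agree by the Krull--Schmidt theorem.
\end{proof}

\section{The Fractional Hecke Eigenproperty}\label{S6}

\subsection{Simplicity}\hfill

By Theorem \ref{Thm-Supp}, $\bA_x(\xi)$ may occupy several components. Over the elliptic locus it nevertheless splits no further.

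\begin{Prop}\label{Prop-simple}
If $a\in A^{ell}$, then $\End\bA_x(\xi)=\C$ for every $\xi\in\Gamma^\vee$.
\end{Prop}
\begin{proof}
Let $e\in\End\bA_x$. The fibre $\M_a$ is proper and $\bA_x$ is torsion-free of rank one. So $e$ acts at the generic point of $\M_a^\chi$ by a constant $e(\chi)$, and these constants determine $e$. By Theorem \ref{Thm-Supp}, it is enough to show that $e(\chi)$ depends only on $\chi|_\Gamma$.

View $\bH_V(e)$ as an element of $\End\bA_x\otimes\End V_x$. Evaluating it at $\chi$ gives $u_V(\chi)\in\End V_x$, natural in $V$. Take $p$ and $s$ as in \S\ref{SS-Comp}. We claim that $u_V(\chi)$ acts on the weight space of $\nu$ in $V_{x,p}$ by $e(\chi-\nu)$.

Let $\lambda$ and $\mu$ lie in the open chamber of a regular element $\re(zs)$. Then $\lambda$ is isolated in $V^\lambda$, and $-\mu$ is isolated in $V^{-\mu}$. Proposition \ref{Prop-extremal} (iii) shows that $\bH_{V^{-\mu},p}(e)$ acts on $\bA_x\otimes v_{-\mu}$ with the constants $e(\chi+\mu)$, where $v_{-\mu}$ is the extremal vector. Applying it again for $\lambda$ and using \eqref{eq-conv}, we obtain the claim for the vector $v_\lambda\otimes v_{-\mu}$. If $\lambda$ and $\mu$ are deep enough in the chamber and $\lambda-\mu=\nu$, every vector of weight $\nu$ in $V$ is the image of $v_\lambda\otimes v_{-\mu}$ under a $\hat G$-map $V^\lambda\otimes V^{-\mu}\to V$ \cite{PRV}. The claim follows by naturality.

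The group $K_a$ is finite, so we may write $e(\chi)=\sum_{\kappa\in K_a}c_\kappa\chi(\kappa)$. The claim says that
\[u_V(\chi)|_p=\sum_{\kappa\in K_a}c_\kappa\,\chi(\kappa)\,\kappa^{-1}.\]
Suppose $c_\kappa\neq0$. By orthogonality of characters, $\kappa^{-1}$ is the value at $p$ of an endomorphism of $V_x$, for every $V$. A morphism of polystable Higgs bundles of degree zero is determined by its value at $p$. So these endomorphisms are natural in $V$ and respect tensor products, and they define an automorphism of $x$. Hence $\kappa\in\Gamma$, as required.
\end{proof}

\subsection{Proof of the main theorem}\hfill

\begin{Thm}\label{Thm-Main}
Let $a\in A$, let $x\in\hat\M_a$ be stable, and let $\Gamma=\Aut(x)$. For $\xi\in\Irr\Gamma$, the sheaf $\bA_x(\xi)$ is nonzero, Cohen--Macaulay, and supported on a union of components of $\M_a$. For every representation $V$ of $\hat G$, we have on $\M\times T^*C$
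\[\bH_V\bA_x\cong\bA_x\boxtimes V_x,\qquad
\bH_V\bA_x(\xi)\cong\bigoplus_{\xi'\in\Irr\Gamma}\bA_x(\xi')\boxtimes\Hom_\Gamma(\xi',\xi\otimes V_x).\]
If $a\in A^\heartsuit$, then $T_{\lambda*}\bA_x(\xi)\cong\bA_x(\xi\otimes\lambda|_\Gamma)$ for all $\lambda\in\X$. If $a\in A^{ell}$, then $\bA_x(\xi)$ is simple.
\end{Thm}
\begin{proof}
The first assertion follows from Propositions \ref{Prop-eigen} and \ref{Prop-fibre}, since $\M_a$ has pure dimension $\dim\Bun_G$. The two isomorphisms are those of Proposition \ref{Prop-eigen}. The last two assertions are Propositions \ref{Prop-transl} and \ref{Prop-simple}.
\end{proof}

By Proposition \ref{Prop-SL}, the case $G=\SL_n$ and $a\in A^{ell}$ gives the full fractional Hecke eigenproperty asked for in \cite{RS}.

\end{document}
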